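\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\md}{\mathcal D}
\newcommand{\mn}{\mathcal N}
\newcommand{\mt}{\mathcal T}
\newcommand{\my}{\mathcal Y}
\newcommand{\mo}{\mathcal O}
\newcommand{\mg}{\mathcal G}
\newcommand{\se}{\mathsf e}

\title[Hydrodynamic limit beyond shocks]{Exponential entropy estimates for the isothermal BGK equation and the hydrodynamic limit beyond shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

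\begin{document}
\allowdisplaybreaks

\begin{abstract}
We consider the one-dimensional isothermal BGK equation with Gaussian equilibria and a nonlocal force, which may be the attractive or repulsive Coulomb force. We prove that, as the relaxation time tends to zero, its solutions converge strongly along subsequences to global entropy solutions of the isothermal Euler system. The limit holds for all times and arbitrarily large data, through shocks and vacuum. The main step is a uniform estimate for a family of exponential functionals which are not kinetic entropies. We then conclude by compensated compactness, using Loewner's theorem to reduce Young measures with unbounded support.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Modulated energy arguments justify the passage from kinetic equations to Euler systems as long as the limiting velocity is Lipschitz. This paper concerns what happens afterwards. We study the kinetic equation
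\begin{equation}\label{bgk}
\pa_t f^\e+v\pa_x f^\e+E^\e\pa_v f^\e=\frac1\e\big(M_{\rho^\e,u^\e}-f^\e\big),\qquad E^\e=-K'\star\rho^\e,
\end{equation}
for $t>0$ and $(x,v)\in\T\times\R$, where $\T=\R/\Z$ and
\[
\rho^\e=\int_\R f^\e\,dv,\qquad \rho^\e u^\e=\int_\R vf^\e\,dv,\qquad M_{\rho,u}(v)=\frac{\rho}{\sqrt{2\pi}}\,e^{-(v-u)^2/2}.
\]
We assume $K'\in BV(\T)$. This includes $K=0$ and the Coulomb kernels $\mp K''=\delta_0-1$. The formal limit of \eqref{bgk} as $\e\to0$ is the isothermal Euler system
\begin{equation}\label{euler}
\pa_t\rho+\pa_x(\rho u)=0,\qquad \pa_t(\rho u)+\pa_x(\rho u^2+\rho)=-\rho\,K'\star\rho .
\end{equation}

For $k\in\R$, let $\lambda(k)\ge1$ be defined by
\begin{equation}\label{lambda}
\lambda(\lambda-1)=k^2 .
\end{equation}
Fix $\kappa>0$. We call $f^\e\ge0$ an \emph{admissible solution} if it satisfies \eqref{bgk} in the Duhamel form \eqref{duh} below, and $(\rho^\e)^{\lambda(\kappa)}e^{\kappa|u^\e|}\in L^\infty(0,T;L^1(\T))$ for every $T>0$. No uniformity in $\e$ is required here. Such solutions exist for the data considered below, see Appendix \ref{app:ex}. Our main result is the following.

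\begin{theorem}\label{thm_main}
Let $K'\in BV(\T)$ and $\kappa>0$. Let $f^\e$ be admissible solutions of \eqref{bgk} whose initial data satisfy
\begin{equation}\label{data}
f_0^\e\to f_0\quad\mbox{in }L^1(\T\times\R),\qquad \sup_\e\iint_{\T\times\R}(f_0^\e)^{\lambda(\kappa)}e^{\kappa|v|}\,dxdv<\infty .
\end{equation}
Then every sequence $\e\to0$ has a subsequence along which
\[
\int_0^T\iint_{\T\times\R}(1+v^2)\,|f^\e-M_{\rho,u}|\,dxdvdt\to0\qquad\mbox{for every }T>0 .
\]
The pair $(\rho,u)$ is a distributional solution of \eqref{euler} on $[0,\infty)\times\T$ with $(\rho,\rho u)|_{t=0}=\int(1,v)f_0\,dv$. It satisfies the entropy inequality
\begin{equation}\label{ent}
\pa_t\Big(\frac{\rho u^2}2+\rho\log\rho\Big)+\pa_x\Big(u\Big(\frac{\rho u^2}2+\rho\log\rho+\rho\Big)\Big)\le-\rho u\,K'\star\rho
\end{equation}
in the sense of distributions, with initial value $\int f_0\big(\frac{v^2}2+\log(\sqrt{2\pi}f_0)\big)dv$.
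\end{theorem}

\begin{remark}
The bound in \eqref{data} holds for small $\kappa$ whenever $f_0^\e$ is bounded in $L^p(e^{q|v|}dxdv)$ for some $p>1$ and $q>0$. We assume no smallness, no bounded variation and no pointwise bound on the density, and the data need not be well prepared. If $f_0=M_{\rho_0,u_0}$, the initial value in \eqref{ent} is the macroscopic entropy. In particular, \eqref{euler} has a global entropy solution whenever $\rho_0^pe^{q|u_0|}\in L^1(\T)$.
\end{remark}

\begin{remark}
The theorem is one-dimensional. It does not cover the Fokker--Planck operator or the kernels $|x|^{-\alpha}$ treated in \cite{CJ} in the smooth regime. Subsequences appear because uniqueness for \eqref{euler} is not known in this class.
\end{remark}

Our starting point is the work of Choi and Jung \cite{CJ}. They derive the isothermal Euler system with singular interactions from a kinetic equation with the same Gaussian equilibria, continuing the relative entropy approach of \cite{BV,KMT,CCJ}. All these results stop when the Euler solution loses regularity. For the role of the Lipschitz bound in the modulated interaction energy estimate, and for counterexamples without it, see \cite{HRS,Ros}.

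Beyond shocks, limits for large data are known for kinetic models with additional structure. Examples are the model of Perthame and Tadmor for scalar laws \cite{PT}, and the vector-valued BGK model for isentropic gases of Berthelin and Bouchut \cite{BB1,BB2}. The latter is the closest earlier work; its equilibria have compact support, and it possesses kinetic invariant domains. For the Boltzmann equation, the limit has been justified near particular discontinuous solutions \cite{Yu,HWWY}. Vanishing viscosity limits were obtained by compensated compactness in \cite{DiP,CP} for isentropic gases, in \cite{SS} for pressures that are isothermal at large density, and in \cite{HW,LS} for the isothermal gas with artificial viscosity. To our knowledge, Theorem \ref{thm_main} is the first compressible Euler limit for all times and general large data from a kinetic equation with Gaussian equilibria, even when $K=0$.

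\subsection{Ideas of the proof}
Compensated compactness requires control of many entropies, whereas the $H$-theorem for \eqref{bgk} provides one. The isothermal system has the entropies $\rho^{\lambda(k)}e^{ku}$ used in \cite{HW}. Their Hessians are not dominated by that of the physical entropy, so they need an estimate of their own.

The functional $\int f^{\lambda}e^{kv}dv$ is conserved by free transport and reduces to a multiple of $\rho^\lambda e^{ku}$ at equilibrium. It is not a kinetic entropy: its production contains a term linear in $f-M$, whose apparent size is $\e^{-1/2}$. However,
\[
f^{\lambda}e^{kv}=f+kvf+k^2\Big(f\log f+\frac{v^2}2f\Big)+O(k^3).
\]
The first two terms are conserved and the third is the physical entropy. Thus the dissipation is of order $k^2$, while the linear term is of order $k^3$. We write the bulk of the linear term as a divergence plus quadratic errors, and bound these errors by the dissipation through velocity averaging. They can then be absorbed when $k$ is small. The expansion fails at relative velocities of order $1/k$, and there we use a pointwise convexity inequality instead. This gives the following estimate.

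\begin{theorem}\label{thm_est}
Under the assumptions of Theorem \ref{thm_main}, there is $k_0\in(0,\kappa)$ with the following property. For $0<|k|\le k_0$, $\lambda=\lambda(k)$ and $T>0$, the quantities
\[
\sup_{t\le T}\iint(f^\e)^\lambda e^{kv}\,dxdv,\qquad
\frac1\e\sup_{|y|\le\e}\int_0^T\iint\big|\delta_yM_{\rho^\e,u^\e}^{\lambda/2}\big|^2e^{kv}\,dxdvdt
\]
are bounded as $\e\to0$. Here $\delta_ya(x)=a(x+y)-a(x)$.
\end{theorem}

An interaction functional next gives the density enough integrability for the div-curl lemma. The resulting Young measure has unbounded support, and the commutation relation is known only for small $k$. We observe that this relation says that a certain function has positive Loewner matrices, and this forces the measure to be a point mass or the vacuum.

Several ingredients have classical sources. Corrected entropies for relaxation go back to Chen, Levermore and Liu \cite{CLL}, and the truncation of large fluctuations is in the spirit of \cite{GSR}. The averaging argument adapts \cite{GLPS}. The interaction functional is of Bony's type \cite{Bony}, and the compactness scheme is that of Tartar and DiPerna \cite{Tar,DiP}. Analytic continuation in the entropy parameter was used by Huang and Wang \cite{HW}, in the presence of invariant regions.

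Section \ref{sec:pre} collects pointwise properties of the exponential entropies. Theorem \ref{thm_est} is proved in Section \ref{sec:est}, and Theorem \ref{thm_main} in Section \ref{sec:lim}.

\section{Exponential entropies: pointwise estimates}\label{sec:pre}

We drop the superscript $\e$ and write $\la v\ra=(1+v^2)^{1/2}$. Mass is conserved, so $|E|\le E_*$ for some $E_*\ge1$ independent of $\e$. We assume $\e\le1/(2E_*)$. Unless stated otherwise, $0<|k|<\min(\kappa,1/10)$, and we set
\[
\lambda=\lambda(k),\qquad \mu=\lambda-1=k^2/\lambda .
\]
A constant $C$ depends at most on $E_*$; in particular, it is independent of $k$. A constant $C_*$ may also depend on $k$, $T$, the data and other fixed exponents, but never on $\e$.

\subsection{Averages along characteristics}
Set $E=0$ for $t<0$. Since $\pa_xE=-K''\star\rho\in L^\infty_tL^1_x$, the divergence-free field $(v,E)$ has a measure-preserving flow in the sense of DiPerna and Lions \cite{DL}. For a function $a$ on $\R\times\T\times\R$, let $a_s(t,x,v)$ be the value of $a$ at time $t-\e s$ on the characteristic through $(t,x,v)$. The velocity changes by at most $\e sE_*$ along this arc. Define
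\[
a^\sharp=\int_0^\infty e^{-s}a_s\,ds,\qquad \mt=\pa_t+v\pa_x+E\pa_v .
\]
Then, in the sense of distributions,
\begin{equation}\label{res}
\e\mt a^\sharp=a-a^\sharp .
\end{equation}
Put $M=M_{\rho,u}$ for $t>0$, and $M(t,x,v)=f_0^\e(x-tv,v)$ for $t<0$. The Duhamel form of \eqref{bgk} is
\begin{equation}\label{duh}
f=M^\sharp .
\end{equation}
For every function $\beta$ we have $\beta(M)^\sharp=\beta(f_0^\e)$ at $t=0$.

We will control moments by the following form of Young's inequality. If $0<p<\lambda(\ell)$, $0\le q<p\ell/\lambda(\ell)$ and $N\ge0$, then
\begin{equation}\label{young}
\la v\ra^Nm^pe^{q|v|}\le m^{\lambda(\ell)}e^{\ell|v|}+C_*e^{-|v|/C_*}\qquad\mbox{for all }m\ge0 .
\end{equation}
Since $k/\lambda(k)$ is increasing, this applies to $(p,q)=(\lambda(k),|k|)$ when $|k|<\ell$. Taking $\ell=\kappa$ shows that the moments used in Section \ref{sec:est} are finite for each fixed $\e$.

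\subsection{The entropies and their linear defect}
We describe a state with $\rho>0$ by $U=(R,u)$, where $R=\log(\rho/\sqrt{2\pi})$. Its Maxwellian is $M_U=e^{R-(v-u)^2/2}$. For the vacuum state, $M_U=0$. Set
\[
h(m,v)=m^\lambda e^{kv},\qquad \eta_k(U)=e^{\lambda R+ku},\qquad q_k(U)=\Big(u+\frac k\lambda\Big)\eta_k(U),
\]
with $\eta_k=q_k=0$ at the vacuum. A Gaussian integration gives
\begin{equation}\label{equil}
\int_\R(1,v)\,h(M_U,v)\,dv=\sqrt{2\pi}\,\alpha\,(\eta_k,q_k)(U),\qquad \alpha=\lambda^{-1/2}e^{\mu/2}.
\end{equation}

\begin{lemma}\label{lem_dual}
For every $k\ne0$, if $f(v)\ge0$ has the mass and momentum of $M_U$, then $\eta_k(U)\le C_*\int h(f,v)\,dv$.
\end{lemma}
\begin{proof}
By scaling and translation we may take $R=u=0$. H\"older's inequality gives
\[
\sqrt{2\pi}=\int f\,(1+kv)\,dv\le\Big(\int f^\lambda e^{kv}dv\Big)^{1/\lambda}\Big(\int(1+kv)_+^{\lambda/\mu}e^{-kv/\mu}dv\Big)^{\mu/\lambda},
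\]
and the last integral is finite.
\end{proof}

We have $\pa_mh(M_U,v)=\lambda e^{\mu R+ku}\omega(v-u)$ with $\omega(z)=e^{kz-\mu z^2/2}$. We subtract an affine function of $v$ and define
\[
\psi(z)=\omega(z)-\alpha\Big(1+\frac{kz}\lambda\Big),\qquad \Psi(U,v)=\lambda e^{\mu R+ku}\psi(v-u).
\]
We also introduce the modulated quantity
\[
B(m,U,v)=h(m,v)-h(M_U,v)-\pa_mh(M_U,v)(m-M_U).
\]

\begin{lemma}\label{lem_pt}
There is an absolute constant $\theta\in(0,1)$ such that the following hold for all sufficiently small $|k|$.
\begin{itemize}
\item[(i)] $\int v^i\,\Psi(U,v)M_U\,dv=0$ for $i=0,1,2$.
\item[(ii)] $|\psi(z)|+|\psi'(z)|\le C|k|^3\la z\ra^3$.
\item[(iii)] $B(m,U,v)\ge\mu e^{kv}\big(m^{\lambda/2}-M_U^{\lambda/2}\big)^2$ for all $m\ge0$.
\item[(iv)] If $b\ge e^{R+1-|v-u|}$, then $b\ge M_U(v)$, and
\[
\Psi(U,v)(m-b)_+\ge-\theta B(m,U,v)\qquad\mbox{for all }m\ge0 .
\]
\end{itemize}
\end{lemma}
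\begin{proof}
(i) The function $\omega(z)e^{-z^2/2}$ is $\sqrt{2\pi}\alpha$ times the normal density with mean $k/\lambda$ and variance $1/\lambda$. By \eqref{lambda}, the second moment of this density is $1/\lambda+k^2/\lambda^2=1$. Hence $\alpha(1+kz/\lambda)e^{-z^2/2}$ has the same moments of order $0,1,2$.

(ii) In the variable $\zeta=kz$,
\[
\psi=e^{\zeta-\zeta^2/(2\lambda)}-\alpha(1+\zeta/\lambda),\qquad \alpha=1+O(k^4),\qquad \lambda=1+O(k^2).
\]
At $\zeta=0$ this function is $O(k^4)$, and its first two derivatives are $O(k^2)$. Its third derivative is bounded on $\R$. Therefore
\begin{equation}\label{taylor}
|\psi|\le C(|k|+|\zeta|)^3,\qquad|\pa_\zeta\psi|\le C(|k|+|\zeta|)^2,
\end{equation}
which gives (ii).

(iii) By homogeneity, the claim is $r^\lambda-1-\lambda(r-1)\ge\mu(r^{\lambda/2}-1)^2$ for $r\ge0$. This reads $(1-\mu)r^\lambda+2\mu r^{\lambda/2}\ge(1+\mu)r$, which is the weighted arithmetic-geometric mean inequality.

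(iv) We may take $R=u=0$, so that $v=z$. Put $b_0=e^{1-|z|}$. Then
\[
\log(b_0/M_U)=1-|z|+z^2/2\ge(1+z^2)/6 .
\]
For $m\ge b\ge b_0$,
\[
B(m,U,z)=\lambda e^{kz}\int_{M_U}^m(r^\mu-M_U^\mu)\,dr\ge\lambda\big(e^{kz}b_0^\mu-\omega\big)(m-b).
\]
It thus suffices to prove $-\psi\le\theta(e^{kz}b_0^\mu-\omega)$, or equivalently
\begin{equation}\label{tail}
\alpha(1+\zeta/\lambda)\le(1-\theta)\,e^{\zeta-\zeta^2/(2\lambda)}+\theta\,e^{\zeta+\mu-|k\zeta|/\lambda}.
\end{equation}
The right-hand side increases with $\theta$. For $|\zeta|\le1$ we have
\[
e^{kz}b_0^\mu-\omega\ge\omega\mu(1+z^2)/6\ge(k^2+\zeta^2)/C .
\]
In view of \eqref{taylor}, inequality \eqref{tail} holds with $\theta=1/2$ when $|k|$ and $|\zeta|$ are at most a small absolute constant $\zeta_0$. It also holds with $\theta=1/2$ when $|\zeta|$ exceeds a large absolute constant $\zeta_1$. Indeed, the left-hand side is negative for $\zeta\le-2$, and the right-hand side is at least $e^{\zeta/2}/2$ for $\zeta>0$.

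On the compact set $\zeta_0\le|\zeta|\le\zeta_1$ we have $1+\zeta<e^\zeta$. So there is $\theta\in[1/2,1)$ such that
\[
1+\zeta<(1-\theta)e^{\zeta-\zeta^2/2}+\theta e^\zeta
\]
on this set. The two sides of \eqref{tail} converge uniformly there to the two sides of this inequality as $k\to0$. This completes the proof.
\end{proof}

\section{Exponential entropies: uniform estimates}\label{sec:est}

We apply $h$ to the Maxwellians in \eqref{duh} before averaging. For $t>0$, set
\[
F=(M^\lambda)^\sharp,\qquad(H,Q)=\int(1,v)\,e^{kv}F\,dv,\qquad G=e^{kv/2}M^{\lambda/2},\qquad g=e^{kv/2}(M^{\lambda/2})^\sharp,
\]
and
\[
\se=e^{kv}\int_0^\infty e^{-s}\big(M_s^{\lambda/2}-M^{\lambda/2}\big)^2ds .
\]
Jensen's inequality and the triangle inequality give
\begin{equation}\label{jensen}
h(f,v)\le e^{kv}F,\qquad g^2\le e^{kv}F,\qquad(g-G)^2\le\se,\qquad G^2\le2e^{kv}F+2\se .
\end{equation}
The quantities to be bounded are
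\[
\md=\frac1\e\int_0^T\iint\se\,dxdvdt,\qquad \mn=\sup_{t\le T}\int H\,dx+\int_0^T\int H\,dxdt .
\]

\subsection{Regularity at the scale of the mean free path}
By \eqref{res},
\begin{equation}\label{eq_g}
\e(\pa_t+v\pa_x)g=S,\qquad S:=G-g+\e E\Big(\frac k2g-\pa_vg\Big).
\end{equation}
We denote by $\|\cdot\|$ the norm of $L^2_{t,x,v}$ and by $\|\cdot\|_{-1}$ that of $L^2_{t,x}H^{-1}_v$.

\begin{lemma}\label{lem_av}
On $(0,T)\times\T\times\R$, and for $|y|\le\e$,
\[
\|\delta_yg\|^2+\|\delta_yG\|^2+\|S\|_{-1}^2\le C\e(\md+\mn).
\]
\end{lemma}
\begin{proof}
Extend $g$ outside $[0,T]$ by transporting its endpoint values freely and multiplying by $\exp(-\operatorname{dist}(t,[0,T])/\e)$. Set $G=0$ there. The first equation in \eqref{eq_g} then holds for all $t\in\R$, with $S=\pm g$ outside $[0,T]$. By \eqref{jensen}, on the whole time line,
\begin{equation}\label{src}
\|g-G\|^2+\|S\|_{-1}^2\le C\e(\md+\mn).
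\end{equation}

For fixed $(t,x)$, the function $\delta_yG$ is a difference of two nonnegative multiples of translates of $e^{-\lambda v^2/4}$. The squared modulus of its Fourier transform in $v$ has the form
\[
e^{-2\eta^2/\lambda}\big((a_1-a_2)^2+2a_1a_2(1-\cos(\eta\Delta))\big),\qquad a_1,a_2\ge0,\quad\Delta\in\R .
\]
Its squared norms in $L^2_v$ and in $H^{-1}_v$ are therefore both comparable to $(a_1-a_2)^2+a_1a_2\min(1,\Delta^2)$. Hence $\|\delta_yG\|\le C\|\delta_yG\|_{-1}$, and
\begin{equation}\label{rev}
\|\delta_yg\|\le C\|\delta_yg\|_{-1}+C\|g-G\| .
\end{equation}

Now take the Fourier transform in $(t,x)$, so that $i\e(\tau+v\xi)\hat g=\hat S$. Only $\xi\ne0$ contributes to $\delta_yg$. Let $\vartheta$ be a smooth cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put $\vartheta_r=\vartheta((v+\tau/\xi)/r)$. Since $L^1_v\subset H^{-1}_v$,
\[
\|\vartheta_r\,\widehat{\delta_yg}\|_{H^{-1}_v}\le Cr^{1/2}\|\widehat{\delta_yg}\|_{L^2_v}.
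\]
Moreover,
\[
(1-\vartheta_r)\,\widehat{\delta_yg}=\frac{e^{i\xi y}-1}{i\e\xi}\,\frac{1-\vartheta_r}{v+\tau/\xi}\,\hat S .
\]
The first factor has modulus at most $1$. The second is bounded in $W^{1,\infty}_v$ by a constant depending only on $r$. Thus
\[
\|\delta_yg\|_{-1}\le Cr^{1/2}\|\delta_yg\|+C(r)\|S\|_{-1}.
\]
We insert this in \eqref{rev}, fix $r$ small and use \eqref{src}.
\end{proof}

Since $u$ is not bounded, we regularize the state separately near each integer velocity $j$. Let $\varphi$ be a smooth probability density supported in $[-1,1]$, let $\varphi_\e=\e^{-1}\varphi(\cdot/\e)$, and let $W(v)=(1,v)e^{-v^2/2}$. Define the $\R^2$-valued quantities
\[
Y_j(t,x)=\int(\varphi_\e\star g)\,W(v-j)\,dv,\qquad \my_j(U)=\int e^{kv/2}M_U^{\lambda/2}\,W(v-j)\,dv,
\]
where the convolution is in $x$. With $U=U(t,x)$ the state of $f$, set
\[
d_j=|Y_j-\my_j(U)|^2+\e^2|\pa_xY_j|^2+\e^2|(\pa_t+j\pa_x)Y_j|^2+\int e^{-|v-j|/3}\se\,dv+\e\big(|Y_j|^2+|\my_j(U)|^2\big).
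\]

\begin{lemma}\label{lem_d}
We have $\sum_{j\in\Z}\int_0^T\int d_j\,dxdt\le C\e(\md+\mn)$.
\end{lemma}
\begin{proof}
For a Schwartz function $w$, we have $\sum_j|\la a,w(\cdot-j)\ra|^2\le C(w)\|a\|_{H^{-1}_v}^2$. Moreover,
\[
\|\varphi_\e\star g-G\|+\e\|\pa_x(\varphi_\e\star g)\|\le\|g-G\|+C\sup_{|y|\le\e}\|\delta_yg\| .
\]
Together with Lemma \ref{lem_av}, this bounds the first two terms of $d_j$. It also bounds the third, because
\[
\e(\pa_t+j\pa_x)Y_j=\la\varphi_\e\star S,W(\cdot-j)\ra-\int\e\pa_x(\varphi_\e\star g)\,(v-j)W(v-j)\,dv .
\]
The remaining terms are bounded by the definition of $\md$ and by \eqref{jensen}.
\end{proof}

\subsection{The corrected entropy balance}
The next proposition is the central step. The errors carry a factor $|k|^3$, whereas the dissipation carries $\mu\ge k^2/2$.

\begin{proposition}\label{prop_cor}
For sufficiently small $|k|$, there are functions $\gamma(t,x,v)$, $D(t,x)$ and $r(t,x)$ such that $(\tilde H,\tilde Q)=(H,Q)-\int(1,v)\gamma\,dv$ satisfies
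\begin{equation}\label{bal}
\pa_t\tilde H+\pa_x\tilde Q=kEH-\frac D\e+r
\end{equation}
in the sense of distributions, with
\begin{equation}\label{Dr}
D\ge(1-\theta)\mu\int\se\,dv,\qquad|r|\le\frac{C|k|^3}\e\sum_jd_j .
\end{equation}
Furthermore,
\begin{align}
|\gamma(v)|&\le C|k|^3\int e^{-|v-v'|/2}e^{kv'}(\varphi_\e\star F)(v')\,dv',\label{gam1}\\
|H-\tilde H|+|Q-\tilde Q|&\le C\sum_j\la j\ra|Y_j|\,d_j^{1/2}.\label{gam2}
\end{align}
\end{proposition}
\begin{proof}
\noindent$\diamond$ (Step 1: localization in the state space) Choose a nonnegative $\chi\in C_c^\infty((-1,1)^2)$ with $\sum_{a\in\Z^2}\chi(\cdot-a)=1$. For $a=(n,j)\in\Z^2$, set
\[
\sigma_a=e^{(\lambda n+kj)/2},\qquad b_a(v)=e^{n+3-|v-j|}.
\]
If $U-a\in[-1,1]^2$, then $b_a(v)\ge e^{R+1-|v-u|}$, so Lemma \ref{lem_pt} (iv) applies with $b=b_a(v)$.

By scaling and translation, $\my_j(U)=\sigma_a\my_0(U-a)$. A Gaussian integration gives
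\[
\my_0(R,u)=e^{\lambda R/2}w_k(u)\Big(1,\frac{k+\lambda u}{2+\lambda}\Big),
\]
where $w_k(u)>0$ is smooth in $(k,u)$. Thus $\my_0$ is a diffeomorphism of $\R^2$ onto the open right half-plane. On compact sets, its bounds and those of its inverse are uniform in $k$. The vacuum is mapped to $0$.

Let $\mo_a=\my_j(a+[-1,1]^2)$. We have $\sigma_a/C\le|p|\le C\sigma_a$ for $p\in\mo_a$. For fixed $j$, each point belongs to at most three of these sets. Define, for $p\in\R^2$,
\[
A_a(p,v)=\chi(U'-a)\Psi(U',v)\quad\mbox{if }p=\my_j(U')\in\mo_a,\qquad A_a(p,v)=0\quad\mbox{otherwise}.
\]
This function is smooth. By Lemma \ref{lem_pt} (ii),
\begin{equation}\label{Abound}
|A_a|+|\pa_vA_a|+\sigma_a|\nabla_pA_a|\le C|k|^3\sigma_a^2e^{-n}\la v-j\ra^3 .
\end{equation}
By Lemma \ref{lem_pt} (i), at $p=\my_j(U')$,
\begin{equation}\label{Aorth}
\int(1,v)\,A_a(p,v)M_{U'}\,dv=0,\qquad\int(1,v)\,\nabla_pA_a(p,v)M_{U'}\,dv=0 .
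\end{equation}
To obtain the second identity, differentiate the first in $U'$. The term in which the derivative falls on $M_{U'}$ vanishes, since $\nabla_{U'}M_{U'}$ is an affine function of $v$ times $M_{U'}$.

\medskip
\noindent$\diamond$ (Step 2: splitting the linear term) Put
\[
m_a=\min(M,b_a),\qquad f_a=m_a^\sharp,\qquad\tilde f_a=\int_0^\infty e^{-s}\min\big(M_s,b_a(v)\big)\,ds .
\]
By \eqref{res},
\begin{equation}\label{bal0}
\pa_tH+\pa_xQ=kEH-\frac1\e\int_\R\int_0^\infty e^{-s}\big(h(M_s,v)-h(M,v)\big)\,dsdv .
\end{equation}
We write $h(M_s,v)-h(M,v)=B(M_s,U,v)+\pa_mh(M,v)(M_s-M)$. Since $f=M^\sharp$ and $M$ have the same mass and momentum, we may replace $\pa_mh(M,v)$ by $\Psi(U,v)$ under the integral. Also, $m_a=M$ wherever $\chi(U-a)\ne0$. The double integral in \eqref{bal0} therefore equals $D+\sum_aL_a$, where
\begin{align*}
D&=\int_\R\int_0^\infty e^{-s}\Big(B(M_s,U,v)+\sum_a\chi(U-a)\Psi(U,v)\big(M_s-b_a(v)\big)_+\Big)\,dsdv,\\
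L_a&=\int A_a(\my_j(U),v)\,(\tilde f_a-m_a)\,dv .
\end{align*}
At vacuum points the sums are absent. Lemma \ref{lem_pt} (iii) and (iv) give the lower bound on $D$ in \eqref{Dr}.

\medskip
\noindent$\diamond$ (Step 3: the truncated differences) Call $a$ \emph{active} at $(t,x)$ if $Y_j\in\mo_a$ or $\my_j(U)\in\mo_a$. For each $j$ at most six indices are active, and $\e\sigma_a^2\le Cd_j$ for each of them. We claim that, for active $a$,
\begin{equation}\label{tr1}
\int\la v-j\ra^4\big(|\tilde f_a-m_a|+|f_a-m_a|\big)\,dv\le Ce^n\sigma_a^{-1}d_j^{1/2}.
\end{equation}
First, $|(b_a)_s-b_a|\le(e^{\e sE_*}-1)b_a$, and hence
\begin{equation}\label{fa}
|f_a-\tilde f_a|\le2\e E_*b_a,\qquad 0\le f_a\le2b_a .
\end{equation}
Next, $|\min(m,b)-\min(m',b)|\le2b^{1-\lambda/2}|m^{\lambda/2}-(m')^{\lambda/2}|$ for $m,m',b\ge0$. Consequently,
\[
|\tilde f_a-m_a|\le2b_a^{1-\lambda/2}e^{-kv/2}\se^{1/2}\le Ce^n\sigma_a^{-1}e^{-|v-j|/3}\se^{1/2}.
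\]
The Cauchy--Schwarz inequality and \eqref{fa} now give \eqref{tr1}.

If $Y_j\in\mo_a$, let $\hat U$ be the state with $\my_j(\hat U)=Y_j$. Then
\begin{equation}\label{tr2}
\int\la v-j\ra^4|f_a-M_{\hat U}|\,dv\le Ce^n\sigma_a^{-1}d_j^{1/2}.
\end{equation}
By \eqref{tr1}, it is enough to prove this with $m_a$ in place of $f_a$. Note that $M_{\hat U}\le b_a$. If $U-a\in[-2,2]^2$, we use $|m_a-M_{\hat U}|\le|M_U-M_{\hat U}|$ and $|U-\hat U|\le C\sigma_a^{-1}|\my_j(U)-Y_j|$. Otherwise, $|\my_j(U)-Y_j|\ge\sigma_a/C$, and we use $|m_a-M_{\hat U}|\le b_a$.

\medskip
\noindent$\diamond$ (Step 4: integration by parts) We replace $\my_j(U)$ by $Y_j$ in $L_a$, using \eqref{Abound} and \eqref{tr1}. We then replace $\tilde f_a$ by $f_a$, using \eqref{fa}. This gives
\[
L_a=\int A_a(Y_j,v)(f_a-m_a)\,dv+O(|k|^3d_j),
\]
and all three terms vanish unless $a$ is active. By \eqref{res}, $f_a-m_a=-\e\mt f_a$. Hence the last integral equals
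\begin{multline*}
-\e\pa_t\int A_af_a\,dv-\e\pa_x\int vA_af_a\,dv\\
+\e\int f_a\nabla_pA_a\cdot\big((\pa_t+j\pa_x)Y_j+(v-j)\pa_xY_j\big)\,dv+\e E\int f_a\,\pa_vA_a\,dv,
\end{multline*}
where $A_a$ is evaluated at $(Y_j,v)$. The product rule is justified because $Y_j\in H^1((0,T)\times\T)$, while $f_a$ and $\e\mt f_a$ are bounded by $2b_a$.

By \eqref{Aorth}, we may replace $f_a$ by $f_a-M_{\hat U}$ in the third term. That term is then $O(|k|^3d_j)$, by \eqref{Abound} and \eqref{tr2}. The fourth term is $O(\e|k|^3\sigma_a^2)=O(|k|^3d_j)$. Summing over the active indices, we obtain \eqref{bal} and \eqref{Dr} with
\[
\gamma=\sum_aA_a(Y_j,v)f_a .
\]

Finally, \eqref{Abound} and \eqref{fa} give $|\gamma|\le C|k|^3\sum_j|Y_j|^2\la v-j\ra^3e^{-|v-j|}$, and \eqref{jensen} gives
\begin{equation}\label{Ybound}
|Y_j|^2\le C\int e^{-|v'-j|}e^{kv'}(\varphi_\e\star F)(v')\,dv' .
\end{equation}
This proves \eqref{gam1}. The bound \eqref{gam2} follows from the first identity in \eqref{Aorth}, together with \eqref{Abound} and \eqref{tr2}.
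\end{proof}

\subsection{Proof of Theorem \ref{thm_est}}
By \eqref{gam1}, $\int|H-\tilde H|\,dx\le C|k|^3\int H\,dx$. We integrate \eqref{bal} and use Lemma \ref{lem_d} to find
\[
\int H(T)\,dx+\frac1\e\int_0^T\!\!\int D\,dxdt\le\int H(0)\,dx+C\int_0^T\!\!\int H\,dxdt+C|k|^3\Big(\md+\sup_{t\le T}\int H\,dx\Big).
\]
The second term on the left is at least $(1-\theta)k^2\md/2$. Choose $k_0$ so small that Proposition \ref{prop_cor} applies, and that $C|k|^3\le(1-\theta)k^2/4$, for $|k|\le k_0$. The term containing $\md$ is then absorbed by half of the dissipation. The supremum is absorbed after taking the supremum over the final time.

Since $\int H(0)\,dx\le C_*$ by \eqref{data} and \eqref{young}, Gr\"onwall's lemma bounds $\mn$ and $\e^{-1}\iint D$. With \eqref{Dr} and Lemma \ref{lem_d}, we arrive at
\begin{equation}\label{unif}
\mn+\md+\|\pa_t\tilde H+\pa_x\tilde Q\|_{L^1((0,T)\times\T)}\le C_*\qquad\mbox{for }0<|k|\le k_0 .
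\end{equation}
Theorem \ref{thm_est} follows from \eqref{jensen} and Lemma \ref{lem_av}.\qed

\section{Application: hydrodynamic limit beyond shocks}\label{sec:lim}

Fix $T>0$, and write $\Omega=(0,T)\times\T$ and $\lambda_0=\lambda(k_0)$. We add the subscript $k$ to the objects of Section \ref{sec:est} when needed. By \eqref{unif} for $\pm k_0$ and Lemma \ref{lem_dual},
\begin{equation}\label{mom}
\sup_{t\le T}\Big(\int\rho^{\lambda_0}e^{k_0|u|}\,dx+\iint\big(M^{\lambda_0}+(M^{\lambda_0})^\sharp\big)e^{k_0|v|}\,dxdv\Big)\le C_* .
\end{equation}
We apply \eqref{young} with $\ell=k_0$ to $m=M$ and to $m=M_s$. For all $p,q,N$ allowed there, we obtain
\begin{equation}\label{mom2}
\sup_{t\le T}\iint\la v\ra^Ne^{q|v|}\big(M^p+(M^p)^\sharp\big)\,dxdv\le C_* .
\end{equation}
Note that $e^{kv}|F-M^\lambda|\le\se^{1/2}\big(2e^{kv}(F+M^\lambda)\big)^{1/2}$. We combine this with \eqref{equil}, \eqref{gam2}, \eqref{Ybound}, \eqref{mom2} and Lemma \ref{lem_d}. The Cauchy--Schwarz inequality then gives
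\begin{equation}\label{close}
\big\|(\tilde H_k,\tilde Q_k)-\sqrt{2\pi}\,\alpha\,(\eta_k,q_k)(U)\big\|_{L^1(\Omega)}\le C_*\e^{1/2}\qquad\mbox{for }0<|k|<k_0 .
\end{equation}

\subsection{Higher integrability of the density}

\begin{lemma}\label{lem_bony}
There are $\lambda_1>1$, independent of $\e$, and sets $\mg^\e\subset\Omega$ such that
\[
|\Omega\setminus\mg^\e|\le C_*\e,\qquad\int_{\mg^\e}\rho^{2\lambda_1}\,dxdt\le C_* .
\]
\end{lemma}
\begin{proof}
Let $k\in(0,k_0)$ be small, to be fixed below, and let $\lambda_1=\lambda=\lambda(k)$. The function $F$ is the same for $k$ and $-k$. We denote by a bar the convolution in $x$ with $P_\e=e^{-|x|/\e}/(2\e)$. It satisfies $\|\bar a\|_{L^\infty(\T)}\le C\e^{-1}\|a\|_{L^1(\T)}$, and $P_\e\star\varphi_\e\le3P_\e$.

Let $(H_\pm,Q_\pm)=P_\e\star(\tilde H_{\pm k},\tilde Q_{\pm k})$. These functions are bounded in $L^\infty_tL^1_x$, by \eqref{mom2} and \eqref{gam1}. Moreover, $\pa_tH_\pm+\pa_xQ_\pm$ is bounded in $L^1(\Omega)$, by \eqref{unif}. Let $\Lambda$ be a bounded periodic function with $\Lambda'=\delta_0-1$. Differentiating $\iint\Lambda(x-y)H_+(x)H_-(y)\,dxdy$ in time, we obtain
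\begin{equation}\label{bony}
\int_\Omega(Q_+H_--H_+Q_-)\,dxdt\le C_* .
\end{equation}
The integrand equals
\[
\iint(v-v')\big(e^{kv}\bar F(v)-\bar\gamma_k(v)\big)\big(e^{-kv'}\bar F(v')-\bar\gamma_{-k}(v')\big)\,dvdv' .
\]
After symmetrization, the part without correctors is
\[
J=\iint(v-v')\sinh\big(k(v-v')\big)\bar F(v)\bar F(v')\,dvdv'\ge0 .
\]
This function is integrable for fixed $\e$. Put $Z=\int\bar F\,dv$. By \eqref{gam1}, the other terms are bounded by
\begin{equation}\label{cross}
Ck^3\iint\la v-v'\ra\cosh\big(k(v-v')\big)\bar F(v)\bar F(v')\,dvdv'\le Ck^3Z^2+Ck^2J,
\end{equation}
where we used $\la w\ra\cosh(kw)\le C(1+k^{-1}w\sinh(kw))$.

We next bound $Z^2$ by $J$. Set $\se_0=e^{-kv}\se_k=e^{kv}\se_{-k}$ and $X=\int\bar\se_0\,dv$. Since $\se_0\le\se_k+\se_{-k}$, we have $\|X\|_{L^1(\Omega)}\le C_*\e$. We also have
\[
F\le2M^\lambda+2\se_0,\qquad M^\lambda\le2F+2\se_0 .
\]
The second inequality gives
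\begin{equation}\label{spread}
\sup_v\overline{M^\lambda}\le\overline{\rho^\lambda}\le C(Z+X).
\end{equation}
By the first, the integral of $\bar F$ over any interval of length $2r$ is at most $Cr(Z+X)+2X$. For a small absolute constant $r$, this is at most $Z/2+CX$. Separating $|v-v'|\le r$ from $|v-v'|>r$ in $Z^2=\iint\bar F(v)\bar F(v')\,dvdv'$, we get
\begin{equation}\label{Z2}
Z^2\le CZX+Ck^{-1}J .
\end{equation}
Since $Z\le C_*/\e$, the product $ZX$ is bounded in $L^1(\Omega)$. Now \eqref{bony}, \eqref{cross} and \eqref{Z2} give
\[
\int_\Omega J\le C_*+Ck^2\int_\Omega J .
\]
Fix $k$ with $Ck^2\le1/2$. Then $J$ is bounded in $L^1(\Omega)$, and $Z$ is bounded in $L^2(\Omega)$.

It remains to remove the convolution. The function $\rho^{\lambda/2}$ is a constant multiple of $\|M^{\lambda/2}\|_{L^2_v}$. Hence Theorem \ref{thm_est} for $\pm k$ implies
\[
\|\delta_y\rho^{\lambda/2}\|_{L^2(\Omega)}^2\le C_*\e(1+|y|/\e)^2\qquad\mbox{for all }y .
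\]
By \eqref{spread},
\[
\rho^\lambda\le2\overline{\rho^\lambda}+2\big(\rho^{\lambda/2}-\overline{\rho^{\lambda/2}}\big)^2\le CZ+X',\qquad\|X'\|_{L^1(\Omega)}\le C_*\e .
\]
We take $\mg^\e=\{X'\le1\}$.
\end{proof}

\subsection{The commutation relation}
Let $c_0=k_0/\lambda_0$. We represent a state by the point $(\rho e^{c_0u},\rho e^{-c_0u})\in[0,\infty)^2$, and regard the whole boundary of this quadrant as the vacuum. For $|k|<k_0$, the function $\eta_k$ is a constant times a product of positive powers of the two coordinates. Hence $\eta_k$ and $q_k$ are continuous on the closed quadrant and vanish on its boundary. By \eqref{mom}, the states $U^\e$ are bounded in $L^{\lambda_0}(\Omega)$ in these coordinates. A subsequence therefore generates a Young measure $\nu_{t,x}$, a probability measure on the closed quadrant.

The function $(p,q)\mapsto\rho^pe^{qu}$ is convex. The point $(1,0)$ is interior to the convex hull of $(0,0)$ and $(\lambda_0,\pm k_0)$. The point $(2,0)$ is interior to the convex hull of these three points and $(2\lambda_1,0)$. Thus there are $\delta>0$ and $k_2\in(0,k_0)$ such that, uniformly for $|k|\le k_2$,
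\begin{equation}\label{dom}
\begin{aligned}
(\eta_k+|q_k|)^{1+\delta}&\le C_*\big(1+\rho^{\lambda_0}e^{k_0|u|}\big),\\
(\eta_k+|q_k|)^{2+\delta}&\le C_*\big(1+\rho^{\lambda_0}e^{k_0|u|}+\rho^{2\lambda_1}\big).
\end{aligned}
\end{equation}

We use the div-curl lemma in the form of Conti, Dolzmann and M\"uller \cite{CDM}. It states the following on a bounded Lipschitz domain. Suppose that $V_1^\e\rightharpoonup V_1$ and $V_2^\e\rightharpoonup V_2$ in $L^2$, that $V_1^\e\cdot V_2^\e$ is equi-integrable, and that $\operatorname{div}V_1^\e$ and $\operatorname{curl}V_2^\e$ are precompact in the dual of $W_0^{1,\infty}$. Then $V_1^\e\cdot V_2^\e\to V_1\cdot V_2$ in distributions.

\begin{lemma}\label{lem_comm}
For almost every $(t,x)$, the measure $\nu=\nu_{t,x}$ has the following properties. The maps $k\mapsto\eta_k$ and $k\mapsto q_k$ are continuous from $[-k_2,k_2]$ to $L^2(\nu)$, and for all $k,k'$ in this interval,
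\begin{equation}\label{comm}
\int(\eta_kq_{k'}-\eta_{k'}q_k)\,d\nu=\int\eta_k\,d\nu\int q_{k'}\,d\nu-\int\eta_{k'}\,d\nu\int q_k\,d\nu .
\end{equation}
\end{lemma}
\begin{proof}
Replace $U^\e$ by the origin outside $\mg^\e$. This does not change the Young measure. For $0<|k|\le k_2$, the fields
\[
V_k^\e=(\eta_k,q_k)(U^\e)\,\mathbf 1_{\mg^\e}
\]
are bounded in $L^{2+\delta}(\Omega)$, by \eqref{mom}, \eqref{dom} and Lemma \ref{lem_bony}. By \eqref{close} and the first line of \eqref{dom}, the difference $\sqrt{2\pi}\,\alpha V_k^\e-(\tilde H_k,\tilde Q_k)$ tends to zero in $L^1(\Omega)$. Bounded subsets of $L^1$ are precompact in the dual of $W_0^{1,\infty}$. So \eqref{unif} shows that $\operatorname{div}_{t,x}V_k^\e$ is precompact there.

We apply the div-curl lemma to $V_k^\e$ and the rotation of $V_{k'}^\e$ by a right angle. This gives \eqref{comm} almost everywhere, for all nonzero rational $k,k'$. By lower semicontinuity, the right-hand sides of \eqref{dom} are $\nu_{t,x}$-integrable for almost every $(t,x)$. Dominated convergence gives the stated continuity, and hence \eqref{comm} for all $k,k'$.
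\end{proof}

\subsection{Reduction of the Young measure}
We recall two classical facts.

The first is Loewner's theorem \cite{Don}. Let $V$ be a real $C^1$ function on an open interval $I$ whose kernel of divided differences is positive semidefinite. Then there are $\beta_0\in\R$, $\beta\ge0$ and a positive measure $\varpi$ on $\R\setminus I$, with $\int(1+s^2)^{-1}d\varpi<\infty$, such that
\begin{equation}\label{loew}
V(c)=\beta_0+\beta c+\int\Big(\frac1{s-c}-\frac s{1+s^2}\Big)d\varpi(s).
\end{equation}

The second concerns functions of \emph{bounded type}, that is, quotients of bounded analytic functions on the upper half-plane \cite[Chapter II]{Gar}. They form a field, which contains every analytic function with nonnegative imaginary part. If such a function $\Theta$ is not identically zero, then its boundary values satisfy $\log|\Theta|\in L^1_{\rm loc}(\R)$.

\begin{proposition}\label{prop_red}
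A probability measure $\nu$ with the properties in Lemma \ref{lem_comm} is either concentrated on the vacuum or a Dirac mass.
\end{proposition}
\begin{proof}
Assume that the open quadrant has positive measure. We use the parameter $c=k/\lambda(k)$, which ranges over an open interval $I\subset(-1,1)$ containing $0$ when $|k|<k_2$. Then $\lambda=1/(1-c^2)$, and the entropy pair becomes
\begin{equation}\label{etac}
\eta^c=\exp\Big(\frac{R+u}{2(1-c)}+\frac{R-u}{2(1+c)}\Big),\qquad q^c=(u+c)\eta^c .
\end{equation}
Put
\[
e_c=\frac{\eta^c}{\int\eta^c\,d\nu},\qquad V(c)=\frac{\int q^c\,d\nu}{\int\eta^c\,d\nu}.
\]
The relation \eqref{comm} reads
\begin{equation}\label{gram}
\frac{V(c')-V(c)}{c'-c}=\int e_ce_{c'}\,d\nu .
\end{equation}
The right-hand side is a continuous Gram kernel. Hence $V$ is $C^1$, Loewner's theorem applies, and \eqref{loew} gives
\[
\int e_ce_{c'}\,d\nu=\beta+\int\frac{d\varpi(s)}{(s-c)(s-c')}\qquad\mbox{for }c,c'\in I .
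\]
So the map $(\sqrt\beta,(s-c)^{-1})\mapsto e_c$ extends to a linear isometry from a closed subspace of $\R\oplus L^2(\varpi)$ into $L^2(\nu)$. By the Riesz representation theorem, for each Borel set $\mathcal K$ there are $\phi_0\in\R$ and a real $\phi\in L^2(\varpi)$ such that
\begin{equation}\label{cauchy}
\int_{\mathcal K}e_c\,d\nu=\phi_0+\int\frac{\phi(s)\,d\varpi(s)}{s-c}\qquad\mbox{for }c\in I .
\end{equation}
The right-hand side is analytic off $\R\setminus I$. Splitting $\phi$ into its positive and negative parts shows that it is of bounded type.

Let $\mathcal K_1$ and $\mathcal K_2$ be compact subsets of the open quadrant, both of positive measure. By \eqref{etac}, the function
\[
\Theta(c)=\int_{\mathcal K_1}\eta^c\,d\nu\Big/\int_{\mathcal K_2}\eta^c\,d\nu
\]
is meromorphic on $\mathbb C\setminus\{\pm1\}$, and it is finite and positive on $(-1,1)$. On $I$ it is a quotient of two functions of the form \eqref{cauchy}. By analytic continuation it is of bounded type, and therefore
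\begin{equation}\label{logint}
\int_{-1}^1|\log\Theta(c)|\,dc<\infty .
\end{equation}

Suppose that $R+u$ is not $\nu$-almost everywhere constant on the open quadrant. We can then choose the two sets so that $\min_{\mathcal K_1}(R+u)-\max_{\mathcal K_2}(R+u)=:\Delta>0$. By \eqref{etac},
\[
\log\Theta(c)\ge\frac\Delta{2(1-c)}-O(1)\qquad\mbox{as }c\uparrow1,
\]
which contradicts \eqref{logint}. The same argument with $c\downarrow-1$ shows that $R-u$ is constant.

Thus the restriction of $\nu$ to the open quadrant is a single atom, of mass $m\in(0,1]$, located at some $(R,u)$. Then $V(c)=u+c$, and \eqref{gram} becomes $1=1/m$. Hence $m=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
The density and the momentum are continuous functions on the closed quadrant, and they vanish on its boundary. By Proposition \ref{prop_red}, $(\rho^\e,\rho^\e u^\e)$ converges in measure on $\Omega$. A diagonal extraction gives a subsequence and a pair $(\rho,u)$ on $(0,\infty)\times\T$ such that $\rho^\e\to\rho$ almost everywhere, and $u^\e\to u$ almost everywhere on $\{\rho>0\}$. Consequently $M^\e\to M_{\rho,u}$ almost everywhere.

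Let $\beta(m)$ be $m$ or $m\log m$, and let $N\ge0$. By \eqref{mom} and Vitali's theorem,
\begin{equation}\label{conv1}
\la v\ra^N\big(\beta(M^\e)-\beta(M_{\rho,u})\big)\to0\qquad\mbox{in }L^1(\Omega\times\R).
\end{equation}
For $0\le m'\le m$ we have
\[
|\beta(m)-\beta(m')|\le C_*\big(m^{1/4}+m^{1/2}\big)\big(m^{\lambda_0/2}-(m')^{\lambda_0/2}\big).
\]
We apply this to $M^\e_s$ and $M^\e$. The Cauchy--Schwarz inequality, \eqref{mom2} with $p\in\{1/2,1\}$, and \eqref{unif} for $\pm k_0$ then yield
\begin{equation}\label{conv2}
\big\|\la v\ra^N\big(\beta(M^\e)^\sharp-\beta(M^\e)\big)\big\|_{L^1(\Omega\times\R)}\le C_*\e^{1/2}.
\end{equation}
For $\beta(m)=m$, these two statements give the asserted convergence of $f^\e$.

The fields $E^\e$ are bounded and converge to $-K'\star\rho$ in $L^1(\Omega)$. We may therefore pass to the limit in the weak form of
\[
\pa_t\rho^\e+\pa_x(\rho^\e u^\e)=0,\qquad\pa_t(\rho^\e u^\e)+\pa_x\int v^2f^\e\,dv=\rho^\e E^\e .
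\]
This gives \eqref{euler} with the stated initial data.

For the entropy inequality, set $L^\e=(M^\e\log M^\e)^\sharp+\frac{v^2}2f^\e$. By \eqref{res} and the convexity of $m\log m$, at points where $\rho^\e>0$,
\[
\mt L^\e\le E^\e vf^\e+\frac1\e\Big(1+\log M^\e+\frac{v^2}2\Big)(M^\e-f^\e).
\]
The expression in the large parentheses is affine in $v$, so the last term has zero integral. Where $\rho^\e=0$, the functions $f^\e$, $M^\e$ and $M^\e_s$ vanish almost everywhere, and so does $\mt L^\e$. Therefore
\[
\pa_t\int L^\e\,dv+\pa_x\int vL^\e\,dv\le\rho^\e u^\e E^\e,\qquad L^\e|_{t=0}=f_0^\e\log f_0^\e+\frac{v^2}2f_0^\e .
\]
We pass to the limit using \eqref{conv1}, \eqref{conv2} and \eqref{data}. Adding $\log\sqrt{2\pi}$ times the continuity equation gives \eqref{ent}.\qed

\appendix

\section{Existence of admissible solutions}\label{app:ex}

We follow the compactness method of Perthame \cite{Per}. Fix $\e>0$, put $\lambda=\lambda(\kappa)$, and let $f_0\ge0$ satisfy $\iint f_0^\lambda e^{\kappa|v|}\,dxdv<\infty$. For $\delta>0$, evaluate the Maxwellian and the force in \eqref{bgk} at time $t-\delta$, and set them to zero for $t<\delta$. The resulting equation is solved by Duhamel's formula on successive intervals of length $\delta$.

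The mass of the solution $f^\delta$ never exceeds that of $f_0$, so $|E^\delta|\le E_*$. By Jensen's inequality in Duhamel's formula, \eqref{equil}, and Lemma \ref{lem_dual} with $k=\pm\kappa$, the quantity $N(t)=\iint(f^\delta)^\lambda e^{\kappa|v|}\,dxdv$ satisfies
\[
N(t)\le e^{\kappa E_*t}\Big(N(0)+\frac{C_*}\e\int_0^tN(s)\,ds\Big).
\]
Hence $N$ is locally bounded, uniformly in $\delta$.

It follows that $(\pa_t+v\pa_x)f^\delta$ is bounded in $L^\lambda+\pa_vL^\lambda$, locally in time. The averaging lemma of DiPerna, Lions and Meyer \cite{DLM} states that averages of such a sequence against test functions in $v$ are precompact in $L^\lambda_{\rm loc}$. Thanks to the exponential weight, the density and the momentum converge in $L^1$ and almost everywhere along a subsequence. Their limits are the moments of the weak limit $f$ of $f^\delta$.

Thus the delayed Maxwellians and forces converge in $L^1$, locally in time, to those of $f$. The flows converge locally in measure, by the stability theorem of \cite{DL}. Since they preserve measure, we can pass to the limit in Duhamel's formula and obtain \eqref{duh}. The bound on $N$ and Lemma \ref{lem_dual} show that $f$ is admissible.

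\end{document}
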